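\documentclass[11pt,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{problem}[thm]{Problem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\eps}{\epsilon}
\newcommand{\shift}{\operatorname{shift}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\mdim}{\operatorname{mdim}}
\newcommand{\edim}{\operatorname{edim}}
\newcommand{\widim}{\operatorname{Widim}}
\newcommand{\ocap}{\operatorname{ocap}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\ind}{\operatorname{ind}}

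\begin{document}

\title{Mean Dimension mod $p$ \& Embedding beyond General Position}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of Gutman, Qiao and Tsukamoto, a dynamical system with the marker property and mean dimension less than $\frac d2$ embeds in the cubical shift $(([0,1]^d)^{\Z},\shift)$. The constant $\frac12$ is known to be optimal. We show that it is needed only at the prime $2$. For each prime $p$ we define a mean dimension mod $p$, $\mdim_p\le\mdim$, and we prove that a system with the marker property embeds as soon as $\mdim(X,T)<d$ and $\mdim_p(X,T)<(1-\frac1p)d$ for all $p$. For infinite minimal systems the embedding is generic. Every one of the constants $1-\frac1p$ is optimal: for each prime $p$ and each $a>0$ we construct a minimal system with $\mdim=\mdim_p=a$ which embeds in the $d$-dimensional cubical shift if and only if $a<(1-\frac1p)d$.
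\end{abstract}

\keywords{Mean dimension, cohomological dimension, cubical shift, marker property, Borsuk--Ulam theorem.}
\subjclass[2020]{37B05, 54F45, 55M10.}

\maketitle

\section{Introduction}

The embedding theorems of topological dynamics are modelled on the Menger--N\"obeling theorem, and they have inherited its factor of two. Jaworski (1974) embedded aperiodic systems of finite dimension in the shift on $[0,1]^{\Z}$. In infinite dimensions the relevant quantity is mean dimension. After results of Lindenstrauss (1999) and Gutman (2015), it was proved by Gutman and Tsukamoto (2020) for minimal systems, and by Gutman, Qiao and Tsukamoto (2019) for systems with the marker property, that $\mdim(X,T)<\frac d2$ suffices for an embedding in $(([0,1]^d)^{\Z},\shift)$. An example of Lindenstrauss and Tsukamoto (2014) shows that $\mdim(X,T)=\frac d2$ does not suffice. On the other hand, mean dimension rules out an embedding only when it exceeds $d$. Between $\frac d2$ and $d$ general position no longer keeps two orbits apart, and one may ask what is responsible for the failures of embedding in this range.

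Our answer is that there is a separate obstruction for each prime. Replacing covering dimension by cohomological dimension with coefficients in $\F_p$ in the definition of mean dimension, one obtains invariants $\mdim_p(X,T)\le\mdim(X,T)$ (see Subsection \ref{sub:mdim}). We prove that a system with the marker property embeds in $(([0,1]^d)^{\Z},\shift)$ whenever
\[
\mdim(X,T)<d\qquad\text{and}\qquad\mdim_p(X,T)<\Big(1-\frac1p\Big)d\quad\text{for all primes }p,
\]
and that for an infinite minimal system a generic observable gives such an embedding (Theorem \ref{thm:main}). These inequalities follow from $\mdim(X,T)<\frac d2$, so the theorems above are special cases. However, only the mod $2$ mean dimension has to be below $\frac d2$. At the prime $3$ the threshold is $\frac{2d}3$, at the prime $5$ it is $\frac{4d}5$, and mean dimension itself may be arbitrarily close to $d$. The generic statement has no counterpart for compacta: embeddings of a compactum $K$ are dense in $C(K,\R^m)$ only if $\dim(K\times K)<m$, which forces $2\dim K\le m$ (see \cite{DRS91}).

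The proof makes no attempt to prevent orbits from colliding. Since $\mdim(X,T)<d$, one can arrange that only boundedly many orbit segments have the same image. It then remains to attach distinct labels to them, continuously, using a negligible number of extra coordinates. The number of coordinates needed is controlled by the Borsuk--Ulam indices of the spaces of $p$-fold collisions, on which $\Z_p$ acts by cyclic permutation. If $\mdim_p(X,T)<(1-\frac1p)d$, these spaces can be made to have bounded index, however large their dimension. This step rests on the splitting theorem of extension theory.

Our second theorem shows that none of the thresholds can be moved. For every prime $p$ and every $a>0$ we build, out of Pontryagin surfaces, a minimal system with $\mdim=\mdim_p=a$ and $\mdim_q\le\frac a2$ for all primes $q\neq p$, which embeds in $(([0,1]^d)^{\Z},\shift)$ exactly when $a<(1-\frac1p)d$ (Theorem \ref{thm:sharp}).

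\subsection*{Remark}
Like the Menger--N\"obeling bound, our condition is sufficient and sharp, but we do not claim that it is necessary for an individual system. The marker property cannot be weakened to aperiodicity, as Dranishnikov and Levin \cite{DL25} have found an aperiodic system of mean dimension zero which embeds in no cubical shift.

\section{Preliminaries}

\subsection{Embedding Dimension}
A topological dynamical system (t.d.s) $(X,T)$ consists of a non-empty compact metric space and a homeomorphism of it. A continuous $f:X\to\R^d$ has an \emph{orbit map} $I_f(x)=(f(T^tx))_{t\in\Z}$. The system embeds in the cubical shift $(([0,1]^d)^{\Z},\shift)$ if and only if $I_f$ is injective for some $f\in C(X,\R^d)$, since $f$ may be rescaled. The least such $d$ is denoted by $\edim(X,T)$.

\subsection{Markers}
Call $E\subset X$ \emph{$n$-sparse} if $E\cap T^jE=\emptyset$ for $0<j<n$, and \emph{sweeping} if it meets every orbit. Following \cite{Gut15}, $(X,T)$ has the \emph{marker property} if for every $n$ there is an $n$-sparse sweeping open set. Infinite minimal systems have this property, and by \cite{Gut15} so do all extensions of aperiodic finite-dimensional systems.

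\subsection{Cohomological Dimension}\label{sub:cd}
A compactum is a compact metrizable space. For an abelian group $G$, $\dim_GK$ is the supremum of the $n$ such that $\check H^n(K,A;G)\ne0$ for some closed $A\subset K$. We write $\dim_p$ for $\dim_{\F_p}$. A CW complex $L$ is an \emph{absolute extensor} of $Y$, written $L\in AE(Y)$, if every continuous map from a closed subset of $Y$ to $L$ extends to $Y$. For separable metrizable $Y$, $S^b\in AE(Y)$ is equivalent to $\dim Y\le b$. We use the following facts.

\begin{enumerate}
\item[(D1)] (\cite[\S\S1--3]{Dra01}) For compacta, $\dim_p\le\dim$, and $\dim_G=\dim_p$ for every non-zero finite abelian $p$-group $G$. The function $\dim_p$ is monotone on closed subsets and additive on products, and on a finite union of closed sets it equals the maximum over these sets.
\item[(D2)] (Extension theorem, \cite{Dra91}) If $K$ is a finite-dimensional compactum and $L$ is a simply connected CW complex, then $L\in AE(K)$ if and only if $\dim_{\pi_k(L)}K\le k$ for all $k$.
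\item[(D3)] (Splitting theorem, \cite{DD01}) If $L_1,L_2$ are countable CW complexes, $K$ is separable metrizable and the join $L_1*L_2$ belongs to $AE(K)$, then there is $Y\subset K$ with $L_1\in AE(Y)$ and $L_2\in AE(K\setminus Y)$.
\end{enumerate}

\subsection{Mean Dimension mod $p$}\label{sub:mdim}
A continuous map $\pi$ on a compact metric space $(Z,\varrho)$ is an \emph{$\eps$-embedding} if $\pi(x)=\pi(y)$ implies $\varrho(x,y)<\eps$. A metrizable target is then covered by open sets whose preimages have diameter less than $\eps$. Let $\widim_\eps(Z,\varrho)$ and $\widim^p_\eps(Z,\varrho)$ be the minima of $\dim K$ and of $\dim_pK$, respectively, over all finite-dimensional compacta $K$ which admit an $\eps$-embedding $Z\to K$. For a t.d.s with metric $\varrho$ put $\varrho_n(x,y)=\max_{0\le t<n}\varrho(T^tx,T^ty)$. Mean dimension (\cite{Gro99,LW00}) is
\[
\mdim(X,T)=\sup_{\eps>0}\lim_{n\to\infty}\frac{\widim_\eps(X,\varrho_n)}n .
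\]

\begin{defn}
The \textbf{mean dimension mod $p$} of $(X,T)$ is
\[
\mdim_p(X,T)=\sup_{\eps>0}\lim_{n\to\infty}\frac{\widim^p_\eps(X,\varrho_n)}n .
\]
\end{defn}

By (D1) the numerator is subadditive in $n$, so the limit exists, and $\mdim_p\le\mdim$. Compatible metrics are uniformly equivalent, so $\mdim_p$ is a conjugacy invariant. If $K$ is a finite-dimensional compactum and $X\subset K^{\Z}$ is a subshift, coordinate projections show that $\mdim(X,\shift)\le\dim K$ and $\mdim_p(X,\shift)\le\dim_pK$.

\subsection{Earlier Work}
Lindenstrauss \cite{Lin99} obtained an embedding in the $d$-dimensional cubical shift for extensions of infinite minimal systems with $\mdim<\frac d{36}$. For extensions of aperiodic finite-dimensional systems, Gutman \cite{Gut15} deduced $\edim\le d+1$ from $\mdim<\frac d{16}$, extending Jaworski's theorem \cite{Jaw74}. The sufficiency of $\mdim<\frac d2$ is proved in \cite{GT20} for minimal systems and in \cite{GQT19} under the marker property, and its optimality in \cite{LT14}. Generic versions are given in \cite{Lev23,GL26}, and amenable groups are treated in \cite{Nar24,GL26}. For arbitrary systems Shi \cite{Shi26} has proved the bound $\frac d2$ with mean dimension replaced by the dynamical dimension of Meyerovitch \cite{Mey26}, which equals $\mdim$ under the marker property. The closest result in the range $\frac d2\le\mdim<d$ is Levin's theorem \cite{Lev23} that a minimal system with $\mdim<d$ has a finite-to-one equivariant map to the $d$-dimensional cubical shift. Cohomology has been used to bound mean dimension from below in \cite{Tsu19,HP22}.

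Several of our tools have predecessors. Towers are built from Voronoi tilings as in \cite{GLT16}. The plan of making the observable encode its own towers, and of applying the Baire theorem in a closed set of observables, appears in \cite{Nar24}, and condition (C2) below is a form of the localization property of \cite{GL26}. The banded matrices of Lemma \ref{lem:filter} are those of \cite{Shi26}. Lifting a finite-to-one map to an embedding by means of an equivariant map on its double points is a classical problem, see \cite{Mel17}. Removing obstructions by self-maps of spheres of suitable degree, as in Lemma \ref{lem:index}, is in the spirit of \"Ozaydin \cite{Oza87}.

\subsection{The Baire Category Argument}\label{sub:baire}
Give $C(X,\R^d)$ the supremum norm. If $D\subset X\times X$ is compact, then the condition
\begin{equation}\label{eq:open}
I_f(x)\ne I_f(y)\quad\text{for all }(x,y)\in D
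\end{equation}
is open in $f$. Indeed, $\sup_t\|f(T^tx)-f(T^ty)\|$ is lower semicontinuous, so under \eqref{eq:open} it is bounded away from zero on $D$. In particular, the set $\mathcal E_\eps$ of those $f$ for which $I_f$ is an $\eps$-embedding is open. The intersection $\bigcap_k\mathcal E_{1/k}$ consists of the $f$ with $I_f$ injective. We shall apply the Baire theorem to the closure of a set of functions of the following kind.

\begin{defn}
A \textbf{channel} for $f\in C(X,\R^d)$ is a pair $(V,U)$ of open sets, with $V$ sweeping and $\overline V\subset U$, such that
\begin{enumerate}
\item[(C1)] $f$ is constant on $\overline U$;
\item[(C2)] if $x\in\overline V$ and $I_f(x)=I_f(y)$, then $y\in U$.
\end{enumerate}
\end{defn}

Thus $f$ carries no information at the visits to $V$, and these visits can be recognized from $I_f$. Condition (C2) has the form \eqref{eq:open}, so it is open in $f$.

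\subsection{Overview}
Notation is collected in Section \ref{sec:notation}. Section \ref{sec:main} states the embedding theorem and reduces it to three propositions. Section \ref{sec:channels} constructs channels and uses them to transmit sparse data. Section \ref{sec:prime} bounds the index of the $p$-fold collisions, and Section \ref{sec:lifting} shows that sparse data then suffice to separate all collisions. The examples are in Section \ref{sec:sharp}. Auxiliary lemmas are proved in the Appendix.

\section{Notation}\label{sec:notation}

\subsection{Functions and covers.}
Euclidean spaces carry the supremum norm, and $\mathbf e_1$ is the first basis vector of $\R^d$. Functions on $X$ are continuous. For $f:X\to\R^d$ and $h:X\to\R^M$ we write $(f,h):X\to\R^{d+M}$ for the pair. For an interval $J\subset\Z$ we write $f^J(x)=(f(T^tx))_{t\in J}$. A family of sets has \emph{order at most $b$} if no point lies in more than $b+1$ of its members. A tuple is \emph{$\eps$-separated} if its entries are at mutual distance at least $\eps$. Every compact metric space has an $\eps$-embedding into some $\R^M$, given by the distances to the points of a finite $\frac\eps3$-dense set.

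\subsection{Densities.}
The \emph{orbit capacity} of $E\subset X$ is
\[
\ocap(E)=\lim_{n\to\infty}\frac1n\max_{x\in X}\#\{0\le t<n: T^tx\in E\}.
\]
The limit is also an infimum. An $n$-sparse set has orbit capacity at most $\frac1n$. The \emph{weight} of $h=(h_1,\dots,h_M):X\to\R^M$ is $\wt(h)=\sum_i\ocap(\{h_i\ne0\})$.

\subsection{Towers.}
An \emph{$n$-tower} is a function $\tau:X\to[0,1]$ such that $\{\tau>0\}$ is $n$-sparse. Its \emph{remainder} is $\beta=1-\sum_{j=0}^{n-1}\tau\circ T^{-j}$. Note that $\beta(x)$ is determined by $I_\tau(x)$, and that $\beta(x)=0$ exactly when $\tau(T^{-j}x)=1$ for some $0\le j<n$.

\subsection{Index.}
The group $\Z_p=\Z/p\Z$ acts on $p$-th powers of spaces by cyclic permutation of the coordinates, and $T$ acts on $X^p$ diagonally. For a compact $\Z_p$-space $C$, let $\ind(C)$ be the least $s$ for which some continuous map $C\to\R^s$ is non-constant on every $\Z_p$-orbit.

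\section{The Embedding Theorem}\label{sec:main}

\begin{thm}\label{thm:main}
Let $(X,T)$ have the marker property and let $d\in\N$. Suppose that
\[
\mdim(X,T)<d\qquad\text{and}\qquad\mdim_p(X,T)<\Big(1-\frac1p\Big)d\quad\text{for every prime }p.
\]
Then $(X,T)$ embeds in $(([0,1]^d)^{\Z},\shift)$. If in addition $(X,T)$ is minimal, then $I_f$ is an embedding for a dense $G_\delta$ set of $f\in C(X,[0,1]^d)$.
\end{thm}

\begin{proof}
Choose an integer $r\ge2$ with $(r+1)\mdim(X,T)<rd$, and then $\theta>0$ so small that
\begin{equation}\label{eq:theta}
\begin{aligned}
(r+1)\mdim(X,T)&<rd\,(1-(r+1)\theta),\\
p\cdot\mdim_p(X,T)&<(p-1)d\,(1-p\theta)\quad\text{for all primes }p\le r.
\end{aligned}
\end{equation}
Let $\mathcal C$ be the set of $f\in C(X,\R^d)$ having a channel $(V,U)$ with $\ocap(\overline U)<\theta$. By Proposition \ref{prop:channel} below, $\mathcal C$ is non-empty, and it is dense if $X$ is minimal.

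We claim that $\mathcal E_\eps\cap\mathcal C$ is dense in $\mathcal C$ for each $\eps>0$. Let $f\in\mathcal C$ have a channel $(V,U)$ as above, and let $\delta(V)>0$ be the constant of Proposition \ref{prop:transmit}. Proposition \ref{prop:separate}, applied with $A=\overline U$, gives a function $g$ arbitrarily close to $f$ and equal to $f$ on $\overline U$, and a function $h$ with $\wt(h)<\delta(V)$, such that $I_{(g,h)}$ is an $\eps$-embedding. Since (C2) is open, we may assume that $(V,U)$ is a channel for $g$. By Proposition \ref{prop:transmit} there are $g'\in\mathcal C$, arbitrarily close to $g$, such that $I_{g'}(x)=I_{g'}(y)$ implies $I_{(g,h)}(x)=I_{(g,h)}(y)$. Such $g'$ lie in $\mathcal E_\eps$, and the claim follows.

By the Baire theorem, the functions with injective orbit map form a dense $G_\delta$ subset of the non-empty complete space $\overline{\mathcal C}$. This proves the first assertion. If $X$ is minimal, then $\overline{\mathcal C}=C(X,\R^d)$. The second assertion follows, because $C(X,(0,1)^d)$ is open in $C(X,\R^d)$ and dense in $C(X,[0,1]^d)$.
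\end{proof}

\begin{cor}
Let $K$ be a compactum with $\dim K<d$ and $\dim_pK<(1-\frac1p)d$ for all primes $p$. Then every subshift of $K^{\Z}$ with the marker property embeds in $(([0,1]^d)^{\Z},\shift)$.
\end{cor}

\begin{rem}
Since $\mdim_p\le\mdim$, only finitely many primes have to be checked. For instance, if $\mdim(X,T)<\frac{2d}3$, the only remaining condition is $\mdim_2(X,T)<\frac d2$.
\end{rem}

In Sections \ref{sec:channels}--\ref{sec:lifting}, $(X,T)$ is assumed to have the marker property.

\section{Channels}\label{sec:channels}

\begin{prop}\label{prop:channel}
Let $\theta>0$. Some $f\in C(X,\R^d)$ has a channel $(V,U)$ with $\ocap(\overline U)<\theta$. If $(X,T)$ is minimal and $\mdim(X,T)<d$, then such functions are dense.
\end{prop}

\begin{proof}
Let $\varphi$ be an $N$-marker function (Lemma \ref{lem:basic}) with $N>\max(1,\frac1\theta)$. Put $f=\varphi\,\mathbf e_1$, $U=T\{\varphi>\frac13\}$ and $V=T\{\varphi>\frac23\}$. Then $f$ vanishes on the $N$-sparse set $\overline U$, and (C2) holds because $I_f(x)$ determines $\varphi(T^{-1}x)$.

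Now let $X$ be minimal with $\mdim(X,T)<d$, and let $f\in C(X,\R^d)$ and $\eta>0$. Choose $b_0>\mdim(X,T)$ and $0<\theta_1<\theta$ with $b_0+3d\theta_1<d$. Fix $x_0\in X$. As $x_0$ is not periodic, Lemma \ref{lem:basic} gives an open $W\ni x_0$ with $\ocap(W)<\theta_1$. After changing $f$ by less than $\eta$ near $x_0$, we may assume that $f$ is constant on $\overline U$, where $U$ is open and $x_0\in U\subset\overline U\subset W$.

We first make the image thin. For large $n$ there is an open cover of $X$ of order at most $b_0n$ on whose members $f^{[0,n)}$ varies by at most $\frac\eta2$. Lemma \ref{lem:gp} gives $F:X\to(\R^d)^n$, within $\eta$ of $f^{[0,n)}$, whose image lies in finitely many affine subspaces of dimension at most $b_0n$. Take an $n$-tower $\tau$ whose remainder satisfies $\ocap(\{\beta\ne0\})<\theta_1$ (Lemma \ref{lem:tower}), and let $g$ be given by Lemma \ref{lem:subst} with $A=\overline U$.

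Let $m$ be large and $x\in X$. At most $\frac mn$ intervals $[j,j+n)\subset[0,m)$ satisfy $\tau(T^jx)=1$. On each of them $I_g(x)$ agrees with $F(T^jx)$, except at the visits to $W$. At most $2\theta_1m+2n$ times in $[0,m)$ are visits to $W$ or lie outside these intervals. Hence $g^{[0,m)}(X)$ lies in finitely many affine subspaces of dimension at most $b_0m+d(2\theta_1m+2n)$. The set $J=\{0\le j<m:T^jx_0\notin\overline U\}$ has more than $(1-\theta_1)m$ elements. So for large $m$ all the vectors
\[
\big(g(T^jy)-g(T^jx_0)\big)_{j\in J},\qquad y\in X,
\]
lie in a finite union $H$ of affine subspaces of $(\R^d)^J$ of codimension at least $2$.

Next we give $x_0$ a signature. Choose $\gamma:X\to[0,1]$ with $\gamma(x_0)=1$ such that $O=\{\gamma>0\}$ is a $2m$-sparse subset of $U$ and $T^jO\cap\overline U=\emptyset$ for $j\in J$. For $v\in(\R^d)^J$ put
\[
g_v=g+\sum_{j\in J}(\gamma\circ T^{-j})\,v_j .
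\]
Then $g_v=g$ on $\overline U$, and $g_v(T^jx_0)=g(T^jx_0)+v_j$ for $j\in J$. Let $y\notin U$. There is at most one $k$ with $|k|<m$ and $T^ky\in O$, and this $k$ is not $0$. Hence for some $\lambda\in[0,1]$ and $0<|k|<m$,
\[
g_v(T^jy)=g(T^jy)+\lambda(S_kv)_j\qquad(j\in J),
\]
where $(S_kv)_j=v_{j-k}$ if $j-k\in J$ and $(S_kv)_j=0$ otherwise. If $I_{g_v}(y)=I_{g_v}(x_0)$, it follows that $(\mathrm{Id}-\lambda S_k)v\in H$. The operator $S_k$ is nilpotent, so $v$ lies in the image of $[0,1]\times H$ under the polynomial map $(\lambda,w)\mapsto(\mathrm{Id}-\lambda S_k)^{-1}w$. These finitely many images have Lebesgue measure zero. Choose $v$ outside them with $\|v\|<\eta$.

The compact set $I_{g_v}(X\setminus U)$ now misses $I_{g_v}(x_0)$, so it misses $I_{g_v}(\overline V)$ for some open $V\ni x_0$. By minimality $V$ is sweeping. Thus $(V,U)$ is a channel for $g_v$, which is within $3\eta$ of the original function.
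\end{proof}

\begin{prop}\label{prop:transmit}
For each sweeping open set $V$ there is $\delta(V)>0$ with the following property. Let $(V,U)$ be a channel for $g$, and let $h:X\to\R^M$ satisfy $\wt(h)<\delta(V)$. Then there are functions $g'$, arbitrarily close to $g$, which have a channel $(V',U')$ with $U'\subset U$, and for which $I_{g'}(x)=I_{g'}(y)$ implies $I_{(g,h)}(x)=I_{(g,h)}(y)$.
\end{prop}

\begin{proof}
Let $\omega$ and $R$ be associated with $V$ by Lemma \ref{lem:basic}, and put $\delta=\delta(V)=\frac1{20R}$. Take an $N_0$-marker function $\varphi$ with $\frac R{N_0}<\delta$, and set
\[
\zeta=\omega\cdot\max_{0\le j<R}\varphi\circ T^{-j},\qquad \chi=\max(0,1-3\zeta).
\]
Then $\{\zeta>0\}\subset V$, $\wt(\zeta)<\delta$, and $\{\zeta=1\}$ is sweeping. The function $\tilde h=(h,\zeta)$ has weight less than $2\delta$. Choose $N$ so large that $\tilde h^{[-2N,2N]}(x)$ has at most $2\delta(4N+1)$ non-zero entries for every $x$, and
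\begin{equation}\label{eq:rows}
\Big\lfloor\frac{2N+1}R\Big\rfloor\ge8\delta(4N+1).
\end{equation}
With the coefficients of Lemma \ref{lem:filter} for $M+1$ and $N$, define
\[
u=\sum_{|k|\le N}\sum_{i=1}^{M+1}\lambda_{k,i}\,\tilde h_i\circ T^k,\qquad g'=g+s\chi u\,\mathbf e_1 .
\]
Here $s>0$ is any number so small that $g'$ satisfies (C2) for $(V,U)$.

Suppose $I_{g'}(x)=I_{g'}(y)$. Let $\mathcal R$ be the set of $t\in[-N,N]$ with $T^tx\in V$ and $\zeta(T^tx)=\zeta(T^ty)=0$. For $t\in\mathcal R$ we have $T^ty\in U$, so $g(T^tx)=g(T^ty)$, and therefore $u(T^tx)=u(T^ty)$. By \eqref{eq:rows}, $|\mathcal R|\ge4\delta(4N+1)$. This is at least the number of non-zero entries of $I_{\tilde h}(x)-I_{\tilde h}(y)$ at the times in $[-2N,2N]$. Lemma \ref{lem:filter} gives $\tilde h(x)=\tilde h(y)$. Applying this to all pairs $(T^tx,T^ty)$ we obtain $I_{\tilde h}(x)=I_{\tilde h}(y)$. Hence $I_{\chi u}(x)=I_{\chi u}(y)$, and so $I_g(x)=I_g(y)$.

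Finally let $U'=\{\zeta>\frac13\}$ and $V'=\{\zeta>\frac23\}$. On $\overline{U'}\subset U$ we have $\chi=0$, so $g'$ is constant there. We have just shown that $I_{g'}(x)$ determines $\zeta(x)$, which gives (C2) for $(V',U')$.
\end{proof}

\section{Collisions of Prime Order}\label{sec:prime}

For functions $g,h$ on $X$, let $C_p(g,h,n,\eps)$ be the compact $\Z_p$-space of all $\mathbf x=(x_0,\dots,x_{p-1})\in X^p$ such that
\[
I_{(g,h)}(x_0)=\dots=I_{(g,h)}(x_{p-1})\qquad\text{and}\qquad\max_{i,j}\varrho_n(x_i,x_j)\ge\eps .
\]
The next proposition is the only place in the proof of Theorem \ref{thm:main} where $\mdim_p$ is used. The bound in it does not depend on $n$.

\begin{prop}\label{prop:prime}
Let $p$ be a prime and $\theta>0$, with $p\cdot\mdim_p(X,T)<(p-1)d(1-p\theta)$. Let $A\subset X$ be closed with $\ocap(A)<\theta$. Let $f\in C(X,\R^d)$, let $\eps,\delta,\eta>0$ and let $n_0\in\N$. Then there are $n\ge n_0$, a function $g\in C(X,\R^d)$ with $g=f$ on $A$ and $\|g-f\|<\eta$, and a function $h$ with $\wt(h)<\delta$, such that
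\[
\ind C_p(g,h,n,\eps)\le6p+4 .
\]
\end{prop}

\begin{proof}
Choose an open $W\supset A$ with $\ocap(W)<\theta$, and $b_0>\mdim_p(X,T)$ with $pb_0<(p-1)d(1-p\theta)$. Choose $0<\eps_1<\frac\eps p$ such that $\varrho(x,y)<\eps_1$ implies $\|f(x)-f(y)\|<\frac\eta2$. Take $n\ge n_0$ so large that $\frac1n<\frac\delta2$, that any $n$ consecutive iterates include fewer than $\theta n$ visits to $W$, and that there is an $\eps_1$-embedding $\pi:(X,\varrho_n)\to K$ into a finite-dimensional compactum with $\dim_pK\le b=\lfloor b_0n\rfloor$.

Let $\mathcal O$ be a finite open cover of $K$ whose members have preimages of $\varrho_n$-diameter less than $\eps_1$. By Lemma \ref{lem:split} there are a closed set $B\subset K$ with $\dim_pB\le2$ and a finite open family $\mathcal V$ of order at most $b$, refining $\mathcal O$, whose union is $K\setminus B$.

Let $D\subset X^p$ be the compact set of tuples which are $\eps_1$-separated for $\varrho_n$, and let $\pi^p:X^p\to K^p$ be the product map. The action of $\Z_p$ on $\pi^p(D)\cap B^p$ is free, and by (D1) this set has $\dim_p\le2p$. By Lemma \ref{lem:index} and the Tietze theorem, some continuous $\Omega:K^p\to\R^{2p+2}$ is non-constant on each of its orbits. The tuples in $D$ on whose orbit $\Omega\circ\pi^p$ is constant form a compact set, whose image under $\pi^p$ misses $B^p$. Hence there is an open $N\supset B$ such that
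\begin{equation}\label{eq:N}
\Omega\circ\pi^p\text{ is non-constant on the orbit of each }\mathbf x\in D\text{ with }\pi^p(\mathbf x)\in N^p .
\end{equation}
Choose a continuous $\nu:K\to[0,1]$ with $\{\nu>0\}=N$, and define $\psi:X^p\to\R^{3p+2}$ by
\[
\psi(\mathbf x)=\big(\varrho_n(x_0,x_1),\dots,\varrho_n(x_0,x_{p-1}),\ \nu(\pi(x_0)),\ \Omega(\pi^p(\mathbf x))\big).
\]

Let $\alpha$ be the preimage under $\pi$ of the cover $\mathcal V\cup\{O\cap N:O\in\mathcal O\}$. If $\pi(x)\notin N$, then $x$ lies in at most $b+1$ members of $\alpha$. Apply Lemma \ref{lem:gp} to $\alpha$ and $f^{[0,n)}$ to obtain $F:X\to(\R^d)^n$. Let $\xi:(X,\varrho)\to\R^M$ be an $\eps$-embedding, and let $\tau$ be an $n$-tower whose remainder satisfies $\ocap(\{\beta\ne0\})<\frac\delta{2M}$. Let $g$ be given by Lemma \ref{lem:subst}, and put $h=(\tau,\beta\xi)$. Then $\wt(h)<\delta$.

We claim that if $\mathbf x\in C_p(g,h,n,\eps)$ and $\tau(x_0)=1$, then $\psi$ is non-constant on the orbit of $\mathbf x$. Assume otherwise. Then for each $l\in\Z_p\setminus\{0\}$ the distance $\varrho_n(x_i,x_{i+l})$ does not depend on $i\in\Z_p$. If it were less than $\eps_1$ then, since $l$ generates $\Z_p$, all distances $\varrho_n(x_i,x_j)$ would be less than $p\eps_1<\eps$. So $\mathbf x\in D$, and no member of $\alpha$ contains two of the $x_i$. Next, $\nu(\pi(x_i))$ does not depend on $i$, so either all of the points $\pi(x_i)$ lie in $N$ or none of them does. The first case is excluded by \eqref{eq:N}. Thus each $x_i$ lies in at most $b+1$ members of $\alpha$. Finally, $\tau(x_i)=1$ for all $i$, so the vectors $F(x_i)$ agree at every time $0\le j<n$ at which none of the points $T^jx_i$ lies in $W$. They therefore agree on a set $J$ of more than $dn(1-p\theta)$ real coordinates. As $pb<(p-1)|J|$, this contradicts Lemma \ref{lem:gp} and proves the claim.

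Define $\Psi:X^p\to\R^{6p+4}$ by
\[
\Psi(\mathbf x)=\Big(\sum_{-n\le u<0}\tau(T^ux_0)\psi(T^u\mathbf x),\ \sum_{0\le u<n}\tau(T^ux_0)\psi(T^u\mathbf x)\Big).
\]
Let $\mathbf x\in C_p(g,h,n,\eps)$, and pick $0\le t<n$ and $i,j$ with $\varrho(T^tx_i,T^tx_j)\ge\eps$. At these two points $\beta$ and $\beta\xi$ agree while $\xi$ does not, so $\beta$ vanishes there. Hence for some $u$ with $t-n<u\le t$ the function $\tau$ equals $1$ at all entries of $T^u\mathbf x$, and $T^u\mathbf x\in C_p(g,h,n,\eps)$. For every $\mathbf x'$ in the $\Z_p$-orbit of $\mathbf x$, the sum in $\Psi(\mathbf x')$ containing the index $u$ equals $\psi(T^u\mathbf x')$, because $\{\tau>0\}$ is $n$-sparse. By the claim, $\Psi$ is non-constant on this orbit.
\end{proof}

\section{Separation of the Collisions}\label{sec:lifting}

\begin{prop}\label{prop:separate}
Let $r\ge2$ and $\theta>0$ satisfy \eqref{eq:theta}, and let $A\subset X$ be closed with $\ocap(A)<\theta$. Let $f\in C(X,\R^d)$ and $\eps,\delta,\eta>0$. Then there are $g\in C(X,\R^d)$, with $g=f$ on $A$ and $\|g-f\|<\eta$, and a function $h$ with $\wt(h)<\delta$, such that $I_{(g,h)}$ is an $\eps$-embedding.
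\end{prop}

We deduce this from a lemma in which there is no dynamics. For a $j$-tuple $z$ and a permutation $\sigma$ of $\{1,\dots,j\}$, write $z^\sigma=(z_{\sigma(1)},\dots,z_{\sigma(j)})$.

\begin{lem}\label{lem:lift}
Let $(Z,\varrho)$ be a compact metric space and let $G:Z\to\R^m$ be continuous. Let $r\ge2$, $S\in\N$ and $\eps_2,\dots,\eps_{r+1}>0$, with $\eps_{j+1}\le\eps_j/8$. Denote by $E_j$ the set of $\eps_j$-separated $j$-tuples contained in a single fiber of $G$. Assume that $E_{r+1}=\emptyset$, and that for $2\le j\le r$ there are continuous maps $\Phi_j:E_j\to\R^S$ such that
\begin{enumerate}
\item[(a)] $\|\Phi_j(z^\sigma)-\Phi_j(z)\|\ge3$ for all $z\in E_j$ and $\sigma\ne\mathrm{id}$;
\item[(b)] $\|\Phi_j(z)-\Phi_j(z')\|\le1$ whenever $\max_i\varrho(z_i,z'_i)\le\eps_{j+1}$.
\end{enumerate}
Then $(G,\ell)$ is an $\eps_2$-embedding for some continuous $\ell:Z\to\R^{3S\cdot r!}$.
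\end{lem}

\begin{proof}[Proof of Proposition \ref{prop:separate} using Lemma \ref{lem:lift}]
Put $c=6r(6r+4)(r!)^2$ and fix $n_0>2c/\delta$. We perturb $f$ finitely many times, never on $A$, by amounts whose sum is less than $\eta$. The final function is called $g$.

\emph{The primes.} Let $\eps_2=\eps$. For $j=2,\dots,r$ in turn we do the following. For each prime $p\le j$ in turn, apply Proposition \ref{prop:prime} to the current function at the scale $\eps_j$. This gives a new current function $g_{j,p}$, a function $h_{j,p}$ of weight less than $\delta/(4r^2)$, an integer $n_{j,p}\ge n_0$, and a continuous $\Psi_{j,p}:X^p\to\R^{6p+4}$ which is non-constant on the orbits in $C_p(g_{j,p},h_{j,p},n_{j,p},\eps_j)$.

By compactness there are $\kappa>0$ and $R_{j,p}\in\N$ with this property: if $\mathbf x\in X^p$ has $\varrho_{n_{j,p}}$-diameter at least $\eps_j$, and the vectors $(g_{j,p},h_{j,p})^{[-R_{j,p},R_{j,p}]}(x_i)$ are within $\kappa$ of each other, then the image of the orbit of $\mathbf x$ under $\Psi_{j,p}$ has diameter at least $\kappa$. We require that all later perturbations add up to less than $\frac\kappa2$, and we multiply $\Psi_{j,p}$ by $3\cdot r!/\kappa$. The final function $g$ will then satisfy:
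\begin{enumerate}
\item[$(*)$] If $\mathbf x\in X^p$ has $\varrho_{n_{j,p}}$-diameter at least $\eps_j$, and $(g,h_{j,p})^{[-R_{j,p},R_{j,p}]}(x_i)$ does not depend on $i$, then $\diam\Psi_{j,p}(\Z_p\mathbf x)\ge3\cdot r!$.
\end{enumerate}
When all primes $p\le j$ have been treated, choose $0<\eps_{j+1}\le\eps_j/8$ so that each $\Psi_{j,p}$ changes by at most $1$ when every entry of its argument moves by at most $\eps_{j+1}$ in the metric $\varrho$.

\emph{The multiplicity.} Let $f_1$ be the current function, and let $\eta_1>0$ be the size still permitted for a perturbation. Choose an open $W\supset A$ with $\ocap(W)<\theta$, and $b_0>\mdim(X,T)$ with $(r+1)b_0<rd(1-(r+1)\theta)$. Take $L$ larger than $8/\delta$ and all the $n_{j,p}$, and so large that the following two things hold. Any $L$ consecutive iterates include fewer than $\theta L$ visits to $W$. There is an open cover of $X$ of order at most $b_0L$, by sets of $\varrho_L$-diameter less than $\eps_{r+1}$ on which $f_1^{[0,L)}$ varies by at most $\frac{\eta_1}2$. Let $F$ be given by Lemma \ref{lem:gp} for this cover and $f_1^{[0,L)}$.

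Let $\xi:(X,\varrho)\to\R^M$ be an $\eps$-embedding, and let $\tau$ be an $L$-tower whose remainder satisfies $\ocap(\{\beta\ne0\})<\frac\delta{8M}$. Let $g$ be obtained from $f_1$, $F$ and $\tau$ by Lemma \ref{lem:subst}. Let $h^*$ consist of $\tau$, $\beta\xi$ and all the $h_{j,p}$. Then $\wt(h^*)<\frac\delta2$.

\emph{The labels.} We apply Lemma \ref{lem:lift} to $Z=\{\tau=1\}$ with the metric $\varrho_L$, and to $G=(g,h^*)^{[-R,L+R]}$, where $R=\max R_{j,p}$. If $z\in E_{r+1}$, the vectors $F(z_i)$ agree on a set $J$ of more than $dL(1-(r+1)\theta)$ coordinates, and $(r+1)b_0L<r|J|$. Lemma \ref{lem:gp} forbids this, so $E_{r+1}=\emptyset$.

For $2\le j\le r$ let $\Phi_j(z)$ be the list of all vectors
\[
\Psi_{j,p}(T^uz_{i_0},\dots,T^uz_{i_{p-1}}),
\]
where $p\le j$ is prime, $u\in n_{j,p}\Z\cap[0,L)$, and $i_0,\dots,i_{p-1}$ are distinct elements of $\{1,\dots,j\}$. After padding with zeros, all $\Phi_j$ take values in $\R^S$ with $S\le r\cdot\frac{2L}{n_0}\cdot r!\cdot(6r+4)$. Condition (b) holds by the choice of $\eps_{j+1}$.

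Suppose that (a) fails for $z$ and $\sigma$. There is a permutation $P$ of the coordinates of $\R^S$ with $\Phi_j(w^\sigma)=P\Phi_j(w)$ for all $w\in E_j$. Since $P$ is an isometry and $\sigma$ has order at most $r!$, the set $\{\Phi_j(z^{\sigma^k}):k\in\Z\}$ has diameter less than $3\cdot r!$. Some power of $\sigma$ has prime order $p\le j$, and hence has a cycle $(i_0\,\dots\,i_{p-1})$. Since $\varrho_L(z_{i_0},z_{i_1})\ge\eps_j$, there is $u\in n_{j,p}\Z\cap[0,L)$ such that $\mathbf x=(T^uz_{i_0},\dots,T^uz_{i_{p-1}})$ satisfies the hypotheses of $(*)$. All elements of $\Psi_{j,p}(\Z_p\mathbf x)$ occur, in one and the same position, in the lists $\Phi_j(z^{\sigma^k})$. This contradicts $(*)$, so (a) holds.

The lemma gives a map $\ell$ with at most $cL/n_0$ coordinates, which we extend continuously to $X$. Then $\wt(\tau\ell)\le c/n_0<\frac\delta2$, so $h=(h^*,\tau\ell)$ has weight less than $\delta$.

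Suppose $I_{(g,h)}(x)=I_{(g,h)}(y)$. Then $\beta(x)=\beta(y)$. If this number is not zero, then $\xi(x)=\xi(y)$ and $\varrho(x,y)<\eps$. Otherwise there is $0\le j<L$ such that $T^{-j}x$ and $T^{-j}y$ both lie in $Z$. They have the same image under $(G,\ell)$, so $\varrho(x,y)\le\varrho_L(T^{-j}x,T^{-j}y)<\eps$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:lift}]
Let $A_j\subset\R^m$ be the compact set of points whose fiber contains a tuple from $E_j$, and let $Y_j=A_j\setminus A_{j+1}$. As $A_{r+1}=\emptyset$, the sets $Y_2,\dots,Y_r$ cover $A_2$.

Fix $j$. Let $a\in Y_j$, and let $z\in E_j$ lie over $a$. Since $a\notin A_{j+1}$, the open balls $B(z_i,\eps_{j+1})$ cover $G^{-1}(a)$. They cut it into $j$ \emph{clusters}, of diameter at most $\eps_j/4$ and at mutual distance at least $3\eps_j/4$. This partition does not depend on $z$, and each tuple from $E_j$ over $a$ has one entry in each cluster.

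It suffices to find, for each $j$, a bounded continuous map $\ell_j:G^{-1}(Y_j)\to\R^{2S(j-1)!+1}$ which separates any two points lying in different clusters of one fiber. Indeed, multiply $\ell_j$ by $\min(1,\dist(G(\cdot),A_{j+1}))$ and extend it by zero to the closed set $G^{-1}(A_j)$. The result is continuous, and it extends to $Z$ by the Tietze theorem. Let $\ell$ consist of these $r-1$ extensions, which together have at most $3S\cdot r!$ coordinates. If $G(x)=G(y)$ and $\varrho(x,y)\ge\eps_2$, then $G(x)$ lies in some $Y_j$ and the points $x,y$ lie in different clusters, so $\ell(x)\ne\ell(y)$.

For every $a\in Y_j$ choose $z(a)\in E_j$ over $a$. Let $O_a$ be the set of $a'\in Y_j$ whose fiber is covered by the balls $B(z(a)_i,\eps_{j+1})$. It is an open neighborhood of $a$ in $Y_j$. For $a'\in O_a$, the $j$ clusters over $a'$ are the traces of these $j$ balls, because no cluster meets two balls and no ball meets two clusters. Let $(\lambda_a)$ be a locally finite partition of unity on $Y_j$ with the support of $\lambda_a$ contained in $O_a$.

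Let $c=(c_1,\dots,c_j)$ be an enumeration of the clusters over $a'\in Y_j$. If $a'\in O_a$, let $z(a,c)$ be the rearrangement of $z(a)$ with $c_i\subset B(z(a,c)_i,\eps_{j+1})$ for all $i$. Put
\[
\Theta(c)=\sum_a\lambda_a(a')\,\Phi_j(z(a,c)).
\]
If $z\in E_j$ lies over $a'$ and $z_i\in c_i$ for all $i$, then $\|\Theta(c)-\Phi_j(z)\|\le1$ by (b). By (a), the $j!$ enumerations of the clusters over $a'$ therefore have distinct values of $\Theta$.

To $x\in G^{-1}(Y_j)$ assign the unordered collection of the $(j-1)!$ vectors $\Theta(c)$, where $c$ runs over the enumerations of the clusters over $G(x)$ with $x\in c_1$. Points in different clusters of one fiber receive disjoint collections. The assignment is continuous. Indeed, for $a''$ close to $a'$ each cluster over $a''$ lies in a small neighborhood of one cluster over $a'$. Under the resulting identification of enumerations, the tuples $z(a,c)$ do not change for the finitely many $a$ which matter near $a'$. The collections lie in the $(j-1)!$-fold symmetric product of a cube in $\R^S$, which is a compact polyhedron of dimension $S(j-1)!$. Composing with an embedding of this polyhedron in $\R^{2S(j-1)!+1}$ gives $\ell_j$.
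\end{proof}

\section{Sharpness at Every Prime}\label{sec:sharp}

\begin{thm}\label{thm:sharp}
Let $p$ be a prime and let $a>0$. There is a minimal t.d.s $(X,T)$ with
\[
\mdim(X,T)=\mdim_p(X,T)=a,\qquad\mdim_q(X,T)\le\frac a2\quad\text{for all primes }q\ne p,
\]
which embeds in $(([0,1]^d)^{\Z},\shift)$ if and only if $a<(1-\frac1p)d$. In other words, $\edim(X,T)=\lfloor\frac p{p-1}a\rfloor+1$.
\end{thm}

For $a=(1-\frac1p)d$ this system satisfies all the inequalities of Theorem \ref{thm:main} except the one at $p$, where equality holds.

We first describe the alphabet. Let $I=[0,1]$. Carry out Pontryagin's construction mod $p$ (see \cite[Example 1.9]{Dra01}) starting from the square $I^2$: triangulate finely, replace every triangle by the mapping cylinder of a $p$-fold covering defined on its boundary circle, repeat, and pass to the inverse limit. One obtains a compactum $\Pi\supset\partial I^2$ and a map $u:\Pi\to I^2$, which is the identity on $\partial I^2=u^{-1}(\partial I^2)$. It satisfies $\dim\Pi=2$ and $\dim_q\Pi=1$ for primes $q\ne p$, and
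\begin{equation}\label{eq:pont}
u^*:H^2(I^2,\partial I^2;\F_p)\to\check H^2(\Pi,\partial I^2;\F_p)\quad\text{is injective.}
\end{equation}
Let $Y$ be the tripod, that is, the tree with center $o$ and three legs of length $1$. Let $K$ be obtained from $Y\times Y$ by replacing each of its nine squares by a copy of $\Pi$, and let $u:K\to Y\times Y$ be the induced map. Then $\dim K=2$ and $\dim_qK=1$ for $q\ne p$. Fix a metric on $K$, give all finite products the maximum metric, and choose $\eps_0>0$ such that points of $K$ at distance less than $\eps_0$ have $u$-images at distance less than $\frac14$.

\begin{prop}\label{prop:BU}
Let $N,m\in\N$.
\begin{enumerate}
\item $\widim^p_{\eps_0}(K^N)\ge2N$.
\item If there is an $\eps_0$-embedding $K^N\to\R^m$, then $2N\le(1-\frac1p)m$.
\end{enumerate}
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:sharp} using Proposition \ref{prop:BU}]
The construction follows the scheme of \cite{LW00,LT14}. Choose an integer $c>\frac a2$, and put $\mathbb A=K^c$ and $\lambda=\frac a{2c}\in(0,1)$. We define sets of words $B_k\subset\mathbb A^{n_k}$, each a product of $m_k>\lambda n_k$ copies of $\mathbb A$ and $n_k-m_k$ singletons. Let $B_0=\mathbb A$. Given $B_k$, let $w_k$ be the concatenation of the words in a finite $\frac1{k+1}$-dense subset of $B_k\times B_k$, and set $B_{k+1}=B_k^s\times\{w_k\}^{s'}$ with $s,s'\ge1$. By choosing the ratio $s/s'$ suitably, and then multiplying $s$ and $s'$ by a large common factor, we arrange that
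\begin{equation}\label{eq:density}
\lambda n_{k+1}+k+1<m_{k+1}<\Big(\lambda+\frac1{k+1}\Big)n_{k+1}.
\end{equation}
Let $X\subset\mathbb A^{\Z}$ consist of the sequences which, for every $k$, are shifts of a bi-infinite concatenation of words from $B_k$. Let $T$ be the shift, and use a metric $\varrho$ on $X$ which dominates the distance between the zeroth coordinates. In a point of $X$, any word of length $n_k$ is part of a word from $B_k\times B_k$. It is therefore within $\frac1{k+1}$ of a subword of $w_k$, and $w_k$ occurs in every point of $X$. Hence $(X,T)$ is minimal.

By compactness there is a left-infinite word whose suffix of length $n_k$ lies in $B_k$ for all $k$. The right-infinite words whose prefix of length $n_k$ lies in $B_k$ for all $k$ form a product of copies of $\mathbb A$ and singletons, whose first $n_k$ factors make up $B_k$. Joining a word of the first kind to one of the second gives a point of $X$. So there are continuous maps $\iota_k:B_k\to X$ with $\iota_k(w)|_{[0,n_k)}=w$. Identifying $B_k$ with $K^{cm_k}$, we see that $\iota_k:K^{cm_k}\to(X,\varrho_{n_k})$ does not decrease distances. By Proposition \ref{prop:BU}(1), $\mdim_p(X,T)\ge\lim2cm_k/n_k=a$. In particular $X$ is infinite.

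Given $\eps>0$, there is $R$ such that for all $n$ the projection to the coordinates in $[-R,n+R)$ is an $\eps$-embedding of $(X,\varrho_n)$. For each $k$, its image lies in a finite union of sets, each homeomorphic to a product of at most $m_k(\frac{n+2R}{n_k}+2)$ copies of $\mathbb A$. Hence $\mdim(X,T)\le2cm_k/n_k$ and, by (D1), $\mdim_q(X,T)\le cm_k/n_k$ for $q\ne p$. Letting $k\to\infty$ gives the stated mean dimensions.

If $a<(1-\frac1p)d$, then $a<d$ and $\frac a2<\frac d2\le(1-\frac1q)d$ for all primes $q$, so $X$ embeds by Theorem \ref{thm:main}. Conversely, let $I_f$ be injective for some $f:X\to[0,1]^d$. By compactness, $f^{[-R,R]}$ is an $\eps_0$-embedding for some $R$. Then $f^{[-R,n_k+R)}\circ\iota_k$ is an $\eps_0$-embedding of $K^{cm_k}$ in $\R^{d(n_k+2R)}$. By \eqref{eq:density} and Proposition \ref{prop:BU}(2),
\[
an_k+2ck<2cm_k\le\Big(1-\frac1p\Big)d\,(n_k+2R)\qquad\text{for all }k\ge1.
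\]
Taking $k>dR$, we conclude that $a<(1-\frac1p)d$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:BU}]
(1) We argue as in \cite{Tsu19}. It is enough to consider an $\eps_0$-embedding $\pi$ of $\Pi^N\subset K^N$ onto a compactum $K'$. A partition of unity on $K'$ gives $w:K'\to I^{2N}$ with $\|w\circ\pi-u^N\|\le\frac14$. Let $\Gamma\subset\Pi^N$ be the set of points with some coordinate in $\partial I^2$, and let $z_0$ be the center of $I^{2N}$. Then $w\circ\pi$ and $u^N$ are linearly homotopic as maps of pairs $(\Pi^N,\Gamma)\to(I^{2N},I^{2N}\setminus\{z_0\})$. By \eqref{eq:pont} and the K\"unneth formula, $u^N$ is non-zero on mod $p$ cohomology in degree $2N$. Hence $\check H^{2N}(K',\pi(\Gamma);\F_p)\ne0$.

(2) All chains and homology groups have coefficients in $\F_p$. We first construct a highly acyclic $\Z_p$-complex of $p$-tuples in $Y^{2N}$. Let $Y_1,Y_2,Y_3$ be the components of $Y\setminus\{o\}$, and let
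\[
Q=Y^p\setminus(Y_1^p\cup Y_2^p\cup Y_3^p).
\]
This is an invariant subcomplex of $Y^p$ with its product cell structure. It is a cone, with apex $(o,\dots,o)$, over the set $Q_1$ of those of its points which have a leaf of $Y$ among their coordinates. The space $Q_1$ is the $p$-fold join $\{1,2,3\}^{*p}$ with the three open simplices $i*\dots*i$ removed. The reduced homology of the join is concentrated in degree $p-1$, where it is the $p$-th tensor power of $\{v\in\F_p^3:\sum_iv_i=0\}$. The cycle $(e_1-e_2)\otimes(e_1-e_3)^{\otimes(p-1)}$ has coefficients $1,0,0$ on the three removed simplices, and by symmetry every triple of coefficients occurs. By the exact sequence of the pair, the reduced homology of $Q_1$ is also concentrated in degree $p-1$.

Let $E\subset Q^{2N}\subset(Y^{2N})^p$ be the invariant subcomplex of points having a leaf among their coordinates. It is homeomorphic to the join of $2N$ copies of $Q_1$, so
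\begin{equation}\label{eq:acyclic}
\tilde H_j(E)=0\qquad\text{for }j<n:=2Np-1 .
\end{equation}
Each point of $E$ is a $p$-tuple in $Y^{2N}$ of diameter at least $1$. Indeed, in some coordinate one entry is the leaf of some $Y_i$, while another entry lies outside $Y_i$.

Now let $\phi:K^N\to\R^m$ be an $\eps_0$-embedding. Regard $K$ as a subset of $\R^5$, and extend $\phi$ continuously to $\R^{5N}$. Let $\tilde E\subset(K^N)^p$ be the preimage of $E$ under the product of the maps $u$. The product map $\phi^p$ sends the compact set $\tilde E$ into the complement of the diagonal of $(\R^m)^p$. It does the same to the open $\rho$-neighborhood $O$ of $\tilde E$ in $\R^{5Np}$, for some $\rho>0$. Projecting and normalizing, we obtain an equivariant map from $O$ to the unit sphere $\mathbb S$ of the orthogonal complement of the diagonal. This sphere has dimension $(p-1)m-1$, and $\Z_p$ acts freely on it.

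By \eqref{eq:pont} the restriction $\check H^1(\Pi)\to H^1(\partial I^2)$ is zero. Hence the boundary circle of each copy of $\Pi$ in $K$ bounds a singular chain in every neighborhood of that copy in $\R^5$. So there is a chain map from the cellular chains of $Y\times Y$ to the singular chains of $\R^5$, which sends vertices and edges to the corresponding vertices and edges in $K$, and each square to a chain in the $\rho$-neighborhood of its copy of $\Pi$. Take the $Np$-th tensor power of this map and compose it with the Eilenberg--Zilber shuffle product, which commutes with permutations of the factors. Restricting to $E$, we get an equivariant augmentation-preserving chain map from the cellular complex $C_*(E)$ to the singular complex of $O$, and hence to the singular complex $C_*(\mathbb S)$.

We finish with the argument of Dold's theorem \cite{Dol83}. Let $P$ be a free resolution of $\F_p$ over $\F_p[\Z_p]$. By \eqref{eq:acyclic} there is an equivariant augmentation-preserving chain map $P_{\le n}\to C_*(E)$, and since $C_*(\mathbb S)$ is free there is one from $C_*(\mathbb S)$ to $P$. The composite $P_{\le n}\to C_*(E)\to C_*(\mathbb S)\to P$ is equivariantly chain homotopic to the inclusion. On coinvariants it therefore induces a surjection onto $H_n(\Z_p;\F_p)\ne0$, which factors through $H_n(\mathbb S/\Z_p)$. Thus $n\le(p-1)m-1$, that is, $2Np\le(p-1)m$.
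\end{proof}

In view of \cite{Shi26} we pose the following question.

\begin{problem}
Is there a mod $p$ version of dynamical dimension for which Theorem \ref{thm:main} holds without the marker property?
\end{problem}

\appendix
\section{}

\begin{lem}\label{lem:basic}
\textup{(a)} If $A\subset X$ is closed and $\ocap(A)<\theta$, then $\ocap(W)<\theta$ for some open $W\supset A$.

\textup{(b)} If $V$ is open and sweeping, there are $\omega:X\to[0,1]$ and $R\in\N$ such that $\{\omega>0\}\subset V$ and any $R$ consecutive iterates of any point include a point of $\{\omega=1\}$. If $V$ is $N$-sparse, we call $\omega$ an \emph{$N$-marker function}.
\end{lem}

\begin{proof}
(a) Choose $n$ such that any $n$ consecutive iterates include fewer than $\theta n$ visits to $A$. By compactness the same holds for a small neighborhood $W$ of $A$. Now use that the limit defining $\ocap(W)$ is an infimum.

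(b) As $\kappa$ decreases to $0$, the open sets $\{\dist(\cdot,X\setminus V)>\kappa\}$ increase to $V$. By compactness, finitely many translates of one of them cover $X$. Take $\omega=\min(1,\kappa^{-1}\dist(\cdot,X\setminus V))$.
\end{proof}

\begin{lem}\label{lem:tower}
If $(X,T)$ has the marker property, then for all $n\in\N$ and $\delta>0$ there is an $n$-tower whose remainder satisfies $\ocap(\{\beta\ne0\})<\delta$.
\end{lem}

\begin{proof}
Let $\varphi$ be an $N$-marker function with $N>2n/\delta$, and let $R$ be its constant from Lemma \ref{lem:basic}. For $x\in X$ and $m,t\in\Z$ put
\[
q^x_m(t)=(t-m)^2+\frac1{\varphi(T^mx)}\in[1,\infty].
\]
The minimum over $m$ is at most $R^2+1$, so it is attained only where $|t-m|\le R$. Let $w^x_m(t)$ be the number $\min_{m'\ne m}q^x_{m'}(t)-q^x_m(t)$, truncated to $[0,1]$. It is positive only if $m$ is the unique minimizer at $t$. It does not change if each $q$ is replaced by $\min(q,R^2+2)$, so it is continuous in $x$. Define
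\[
\tau(x)=\sum_{m\in n\Z}\ \min_{0\le t<n}w^x_m(t),\qquad\text{so that}\qquad\tau(T^jx)=\sum_{m\in j+n\Z}\ \min_{j\le t<j+n}w^x_m(t).
\]
At most one term of each sum is non-zero. If $\tau(x)$ and $\tau(T^jx)$ were both positive with $0<j<n$, the minimizer at $t=j$ would lie in both $n\Z$ and $j+n\Z$. So $\tau$ is an $n$-tower.

Fix $x$, and let $J_m\subset[m-R,m+R]$ be the set of $t$ at which $m$ is a minimizer. The difference of two finite functions $q^x_{m'}$ and $q^x_m$, with $m'\ne m$, is affine in $t$ with slope of absolute value at least $2$. Hence $J_m$ is an interval, and $w^x_m=1$ on $J_m$ except possibly at its endpoints. It follows that $\beta(T^tx)\ne0$ for at most $2n$ times $t\in J_m$. The intervals $J_m$ cover $\Z$, and the indices $m$ with $J_m\ne\emptyset$ are at least $N$ apart. Therefore $\ocap(\{\beta\ne0\})\le2n/N<\delta$.
\end{proof}

\begin{lem}\label{lem:subst}
Let $A\subset W\subset X$, with $A$ closed and $W$ open. Let $\tau$ be an $n$-tower, let $f\in C(X,\R^d)$, and let $F=(F_0,\dots,F_{n-1}):X\to(\R^d)^n$ satisfy $\|F-f^{[0,n)}\|<\eta$. Then there is $g\in C(X,\R^d)$, with $g=f$ on $A$ and $\|g-f\|<\eta$, such that $g(T^jx)=F_j(x)$ whenever $\tau(x)=1$, $0\le j<n$ and $T^jx\notin W$.
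\end{lem}

\begin{proof}
Take $\chi:X\to[0,1]$ equal to $0$ on $A$ and to $1$ outside $W$, and set
\[
g(x)=f(x)+\chi(x)\sum_{j=0}^{n-1}\tau(T^{-j}x)\big(F_j(T^{-j}x)-f(x)\big).
\]
The assertions follow because at most one term of the sum is non-zero.
\end{proof}

\begin{lem}\label{lem:gp}
Let $\tilde F:X\to\R^m$ vary by at most $\frac\eta2$ on each member of a finite open cover $\alpha$. There is $F:X\to\R^m$ with $\|F-\tilde F\|<\eta$ which has the following properties for all $b\ge0$.
\begin{enumerate}
\item If $\alpha$ has order at most $b$, then $F(X)$ lies in finitely many affine subspaces of dimension at most $b$.
\item Suppose that each of $x_1,\dots,x_k$ lies in at most $b+1$ members of $\alpha$, and that no member contains two of them. If $J\subset\{1,\dots,m\}$ and $kb<(k-1)|J|$, then the vectors $F(x_1)|_J,\dots,F(x_k)|_J$ are not all equal.
\end{enumerate}
\end{lem}

\begin{proof}
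Let $F=\sum_{O\in\alpha}\psi_Ov_O$, where $(\psi_O)$ is a partition of unity subordinate to $\alpha$ and $v_O$ is within $\frac\eta4$ of a point of $\tilde F(O)$. The estimate and (1) are clear. For (2), fix disjoint non-empty subfamilies $\alpha_1,\dots,\alpha_k$, with at most $b+1$ members each, and $J$ with $kb<(k-1)|J|$. The affine hull of $\{v_O|_J:O\in\alpha_i\}$ is $u_i+L_i$, where $u_i$ is one of these vectors and $L_i$ is spanned by their differences. If the $k$ hulls have a common point, then $(u_1,\dots,u_k)$ lies in the sum of the diagonal of $(\R^J)^k$ and $L_1\times\dots\times L_k$. This subspace has dimension at most $|J|+kb<k|J|$. Fixing the differences and applying Fubini's theorem, we see that for almost every $(v_O)$ the hulls have no common point. Only finitely many choices of the $\alpha_i$ and of $J$ have to be considered.
\end{proof}

\begin{lem}\label{lem:filter}
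Let $M,N\in\N$. There are real numbers $\lambda_{k,i}$, for $|k|\le N$ and $1\le i\le M$, with the following property. Let $\Delta=(\Delta_{t,i})\in(\R^M)^{\Z}$, and suppose that $\sum_{k,i}\lambda_{k,i}\Delta_{t+k,i}=0$ for all $t$ in a set $\mathcal R\subset[-N,N]$. If at most $|\mathcal R|$ of the entries $\Delta_{t,i}$ with $|t|\le2N$ are non-zero, then $\Delta_{0,i}=0$ for all $i$.
\end{lem}

\begin{proof}
Let $\vartheta$ be a transcendental real number and put $\lambda_{k,i}=\vartheta^{(Mk+i)^2}$. Consider the matrix with rows $t\in[-N,N]$ and columns $(s,i)$, $|s|\le2N$, whose entry is $\lambda_{s-t,i}$ if $|s-t|\le N$ and $0$ otherwise. Order the columns by the value of $Ms+i$.

A square submatrix is non-singular as soon as its rows can be matched with its columns through non-zero entries. Indeed, in such a matching, uncrossing an inverted pair preserves the constraints $|s-t|\le N$ and strictly decreases $\sum(Ms+i-Mt)^2$. So the order-preserving matching contributes the unique term of lowest degree to the determinant, regarded as an integer polynomial in $\vartheta$.

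Keep only the rows in $\mathcal R$ and the columns where $\Delta$ is non-zero, and suppose that $\Delta_{0,i}\ne0$. Then the column $(0,i)$ is a linear combination of the others. The others have rank $e<|\mathcal R|$. Choose a non-singular $e\times e$ submatrix of them, which necessarily has a matching through non-zero entries. Add the column $(0,i)$ and an unused row. All entries of this column are non-zero, so the matching extends and the enlarged matrix is non-singular. This is a contradiction.
\end{proof}

\begin{lem}\label{lem:split}
Let $b\ge0$ be an integer, let $K$ be a finite-dimensional compactum with $\dim_pK\le b$, and let $\mathcal O$ be a finite open cover of $K$. There are a closed set $B\subset K$ with $\dim_pB\le2$ and a finite open family of order at most $b$, refining $\mathcal O$, whose union is $K\setminus B$.
\end{lem}

\begin{proof}
Let $L$ be the Moore space obtained by attaching a $3$-cell to $S^2$ along a map of degree $p$. The join $S^b*L$ is simply connected, and its only non-zero reduced homology group is $\Z_p$, in degree $b+3$. By the Hurewicz and Serre theorems its homotopy groups are finite $p$-groups, which vanish below degree $b+3$. So $S^b*L\in AE(K)$ by (D1) and (D2). By (D3) there is $Y\subset K$ with $\dim Y\le b$ and $L\in AE(K\setminus Y)$.

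Choose a finite cover of $Y$ of order at most $b$ by relatively open sets $E$, each contained in some $O_E\in\mathcal O$. Replace $E$ by the open subset
\[
\{z\in O_E:\dist(z,E)<\dist(z,Y\setminus E)\}
\]
of $K$, which contains $E$. If $z$ lies in several of the new sets, then a point of $Y$ almost nearest to $z$ lies in all the corresponding sets $E$. So the order is still at most $b$. The complement $B$ of the union of the new sets is a compact subset of $K\setminus Y$. Hence $L\in AE(B)$, and as $\pi_2(L)=\Z_p$, (D2) gives $\dim_pB\le2$.
\end{proof}

\begin{lem}\label{lem:index}
If $\Z_p$ acts freely on a finite-dimensional compactum $C$ with $\dim_pC\le2p$, then $\ind(C)\le2p+2$.
\end{lem}

\begin{proof}
Let $k=2p+1$, and let $\Z_p$ act on $S^k\subset\mathbb C^{p+1}$ by multiplication with $p$-th roots of unity. It suffices to find an equivariant map $C\to S^k$. For a positive integer $q\equiv1\pmod p$, raising the first coordinate to the $q$-th power and normalizing gives an equivariant self-map of $S^k$ of degree $q$. Let $\Sigma$ be the mapping telescope of the sequence of all these maps. Every prime other than $p$ divides infinitely many of the degrees, so $\Sigma$ is the localization of $S^k$ at $p$. Thus $\Sigma$ is $(k-1)$-connected, and $\pi_k(\Sigma)=\Z_{(p)}$ with trivial action of $\Z_p$. As $k$ is odd, Serre's theorem shows that $\pi_j(\Sigma)$ is a finite $p$-group for $j>k$.

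The quotient $Q=C/\Z_p$ is a finite union of closed sets homeomorphic to closed subsets of $C$. So it is finite-dimensional, and $\check H^j(Q;\F_p)=0$ for $j\ge k$. Write $Q$ as the inverse limit of a sequence of compact polyhedra $Q_i$ of dimension at most $\dim Q$. After discarding finitely many terms, the covering $C\to Q$ is induced from compatible principal $\Z_p$-bundles $C_i\to Q_i$. For an abelian group $G$ with an action of $\Z_p$, let $H^j(Q;G)$ be the direct limit of the cohomology groups of the $Q_i$ with the corresponding local coefficients. If $G$ is a finite $p$-group, it has an invariant filtration whose quotients are $\F_p$ with trivial action. By exactness, $H^j(Q;G)=0$ for $j\ge k$. Moreover, the vanishing of $H^k(Q;\F_p)$ implies that $H^{k+1}(Q;\Z_{(p)})$ has no $p$-torsion.

We construct a section of $C_i\times_{\Z_p}\Sigma\to Q_i$, for large $i$, one skeleton at a time. A section exists over the $k$-skeleton. The primary obstruction is induced from $H^{k+1}(B\Z_p;\Z_{(p)})$, so it is annihilated by $p$ and vanishes in the direct limit. Every later obstruction lies in $H^{j+1}(Q_i;\pi_j(\Sigma))$ for some $j>k$, so it too vanishes in the direct limit. At each step we pull the partial section back, along a cellular approximation of a bonding map, to a later $Q_i$ on which the obstruction class is zero. There it can be modified so as to extend over the next skeleton. The dimensions of the $Q_i$ are bounded, so finitely many steps give a global section, and with it an equivariant map $C\to\Sigma$. Its image is compact, so it lies in a finite part of the telescope, which retracts equivariantly onto a copy of $S^k$.
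\end{proof}

\end{document}
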